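\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability for higher eigenvalues]{Sharp stability of isoperimetric inequalities for higher Laplace eigenvalues on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp quantitative form of the inequality $\bar\lambda_k\leqslant 8\pi k$ on the two-sphere, for every $k$. An almost maximal measure is shown to be $W^{-1,2}$--close to the area measure of a sum of $k$ round metrics. The eigenvalue deficit controls both the square of this distance and the interaction between the summands. The corresponding constants, $4$ and $32\pi$, are asymptotically optimal and do not depend on $k$. As a consequence, we prove the stability conjecture of Karpukhin, Nahon, Polterovich and Stern in a norm stronger than the conjectured one, and we find the optimal exponent in the dual of each space $C^\alpha\cap W^{1,2}$. Quantitative stability is also proved for all eigenvalues on the projective plane, and qualitative stability for all eigenvalues in every conformal class.
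\end{abstract}

\section{Introduction and main results}

\subsection{Stability of isoperimetric inequalities}
Let $M$ be a closed connected surface with a conformal class $\mC$. Denote by $\lambda_k(M,g)$ the $k$-th nonzero Laplace eigenvalue of a metric $g$, and put
\[
\bar\lambda_k(M,g)=\lambda_k(M,g)\area(M,g),\qquad \Lambda_k=\Lambda_k(M,\mC)=\sup_{g\in\mC}\bar\lambda_k(M,g).
\]
A metric attaining $\Lambda_k$, possibly with finitely many conical singularities, is called \emph{$\bar\lambda_k$-conformally maximal}. By \cite{CE} and \cite{Pet1}, respectively,
\begin{equation}\label{eq:gaps}
\Lambda_{k+1}\geqslant\Lambda_k+8\pi,\qquad\text{and}\qquad \Lambda_1>8\pi\ \text{ if } M\neq\Sp.
\end{equation}
On the sphere and on the projective plane all these numbers are known:
\begin{equation}\label{eq:values}
\Lambda_k(\Sp)=8\pi k,\qquad \Lambda_k(\RP)=4\pi(2k+1).
\end{equation}
The case $k=1$ goes back to Hersch \cite{Her} and Li--Yau \cite{LY}, and $\Lambda_2(\Sp)$ was found in \cite{Nad,PetS2}. The general case is due to Karpukhin, Nadirashvili, Penskoi and Polterovich \cite[Theorem 1.2]{KNPP1} for $\Sp$, and to Karpukhin \cite[Theorem 1.2 and Section 2]{Kar} for $\RP$. The last two papers also give the following rigidity statement.
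\begin{itemize}
\item[(R)] On $\Sp$ and $\RP$, a metric induced by a harmonic map into a sphere attains $\Lambda_k$ only if $k=1$ and the metric has constant curvature.
\end{itemize}
For $k\geqslant2$ the values \eqref{eq:values} are approached by metrics developing spherical bubbles.

The stability problem asks for a description of the metrics for which the deficit $\Lambda_k-\bar\lambda_k$ is small. Karpukhin, Nahon, Polterovich and Stern \cite{KNPS} studied it for $k=1,2$. Here we treat arbitrary $k$.

\subsection{Eigenvalues of measures}
We work in the setting of \cite{Kok,KS1,KNPS}. A Radon measure $\mu$ on $M$ is \emph{admissible} if the inclusion $C^\infty(M)\to L^2(\mu)$ extends to a compact operator on $W^{1,2}(M)$. Such a measure has no atoms. Its eigenvalues $0=\lambda_0(\mu)<\lambda_1(\mu)\leqslant\dots$ are the min-max values of the quotient $\int|df|^2/\int f^2d\mu$, and $\bar\lambda_k(\mu)=\lambda_k(\mu)\mu(M)$. We omit the area element in conformally invariant integrals. For $g\in\mC$ we write
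\[
\|\varphi\|^2_{W^{1,2}(g)}=\int|d\varphi|^2+\int\varphi^2dv_g,
\]
and $\|\cdot\|_{W^{-1,2}(g)}$ is the dual norm. Measures are normalized by $\lambda_k(\mu)=2$.

\subsection{Stability on the sphere}
Let $g_0$ be the standard metric on the unit sphere. A \emph{round metric} is a pullback of $g_0$ by a conformal automorphism. It is shown in \cite[Theorem 1.2]{KNPS} that if $\lambda_1(\mu)=2$, then
\begin{equation}\label{eq:KNPS}
8\pi-\bar\lambda_1(\mu)\geqslant 2\|\mu-dv_g\|^2_{W^{-1,2}(g)}
\end{equation}
for some round metric $g$. For $k=2$, \cite[Theorem 1.6]{KNPS} bounds the $(C^1)^*$ distance from a conformal image of $\mu$ to a measure $dv_{g_0}+4\pi\delta_p$. The analogous bound for all $k$ is \cite[Conjecture 1.7]{KNPS}. More recently, Wang and Zeng \cite{WZ} obtained remainder terms in Hersch's inequality for the sum of three reciprocal eigenvalues, and in the inequality for $\bar\lambda_2$, the latter in terms of $\lambda_1$.

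Dirac measures do not belong to $W^{-1,2}$. Nevertheless, \eqref{eq:KNPS} does extend to higher eigenvalues, provided that each bubble is represented by a round metric. The set of round metrics with the distance
\[
d(g,g')=\tfrac12\log\max_{\Sp}(g/g')
\]
is the hyperbolic space $\mathbb H^3$. Seen from $g$, the metric $g'$ is a bubble of size $e^{-d(g,g')}$.

\begin{theorem}[Stability of the inequality $\bar\lambda_k\leqslant8\pi k$]\label{thm:sphere}
For every $k\geqslant1$ and $\eta\in(0,1)$ there is $\delta_0>0$ with the following property. Let $\mu$ be an admissible measure on $\Sp$ with $\lambda_k(\mu)=2$ and $8\pi k-\bar\lambda_k(\mu)<\delta_0$. Then there are round metrics $g_1,\dots,g_k$ such that, for $G=g_1+\dots+g_k$,
\begin{equation}\label{eq:main}
8\pi k-\bar\lambda_k(\mu)\geqslant(1-\eta)\Big(4\,\|\mu-dv_G\|^2_{W^{-1,2}(G)}+32\pi\max_{i\neq j}e^{-d(g_i,g_j)}\Big).
\end{equation}
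For $k=1$ the last term is absent.
\end{theorem}

The estimate is conformally invariant, and it describes $\mu$ at the scale of every bubble. In particular, a maximizing sequence can only degenerate to $k$ round spheres, as asked in \cite[Remark 1.3]{KNPP1}. To pass to Dirac measures, put $X_\alpha=C^\alpha\cap W^{1,2}$ for $0<\alpha\leqslant1$, with both norms taken with respect to $g_0$. Thus $X_1=C^1$.

\begin{corollary}\label{cor:dirac}
Let $k\geqslant1$, $0<\alpha\leqslant1$ and $\gamma=\max\{2,1/\alpha\}$. There is $c=c(k,\alpha)>0$ such that for every admissible measure $\mu$ on $\Sp$ with $\lambda_k(\mu)=2$ one can find a conformal automorphism $\Phi$ and points $p_1,\dots,p_{k-1}$, not necessarily distinct, with
\begin{equation}\label{eq:dirac}
8\pi k-\bar\lambda_k(\mu)\geqslant c\,\Big\|dv_{g_0}+4\pi\sum_{i=1}^{k-1}\delta_{p_i}-\Phi_*\mu\Big\|^{\gamma}_{X_\alpha^*}.
\end{equation}
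\end{corollary}

The case $\alpha=1$ is \cite[Conjecture 1.7]{KNPS}. The quadratic estimate persists down to $\alpha=\frac12$. Hence the space $(C^1)^*$ is not optimal even for $k=2$, a point left open in \cite{KNPS}. Theorem \ref{thm:sphere} and Corollary \ref{cor:dirac} are proved in Section \ref{sec:proofs}. Their sharpness is established in Section \ref{sec:sharp}, in the following form.

\begin{theorem}[Sharpness]\label{thm:sharp}
\textup{(i)} Fix $k\geqslant1$. Suppose that the conclusion of Theorem \ref{thm:sphere} holds for some $\delta_0>0$ with the right-hand side of \eqref{eq:main} replaced by
\[
A\|\mu-dv_G\|^p_{W^{-1,2}(G)}+B\max_{i\ne j}e^{-d(g_i,g_j)},\qquad A>0,\quad B\geqslant0,\quad 0<p\leqslant2.
\]
Then $p=2$ and $A\leqslant4$. If $k\geqslant2$, then also $B\leqslant32\pi$.

\textup{(ii)} For $k\geqslant2$ and $0<\alpha\leqslant1$, the exponent $\gamma$ in \eqref{eq:dirac} cannot be decreased.
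\end{theorem}

\begin{remark}[\emph{Smallness of the deficit}]
For $k=1$ and a small deficit, Theorem \ref{thm:sphere} raises the constant $2$ in \eqref{eq:KNPS} to the optimal value. Some smallness is needed for this. Indeed, testing with $\varphi=1$ shows that no constant larger than $2$ is possible when $\bar\lambda_k(\mu)$ is close to zero. Our threshold $\delta_0$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Stability on the projective plane}
Let $\iota$ be the antipodal map. We identify objects on $\RP$ with their $\iota$-invariant lifts to $\Sp$. The next theorem extends the case $k=1$, contained in \cite[Corollary 1.12]{KNPS}, to all eigenvalues.

\begin{theorem}\label{thm:RP2}
For every $k\geqslant2$ there are $c,\delta_0>0$ with the following property. Let $\mu$ be an admissible measure on $\RP$ with $\lambda_k(\mu)=2$, and let $\delta=4\pi(2k+1)-\bar\lambda_k(\mu)$. If $\delta<\delta_0$, then there are round metrics $g_1,\dots,g_{k-1}$ on $\Sp$ such that
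\[
\delta\geqslant c\,\big(\|\mu-dv_G\|^2_{W^{-1,2}(G)}+e^{-L}\big),\qquad G=3g_0+\sum_{j=1}^{k-1}(g_j+\iota^*g_j).
\]
Here $L$ is the least mutual distance between the $2k-1$ metrics $g_0$, $g_j$, $\iota^*g_j$. Moreover, for any value of $\delta$ there are $p_1,\dots,p_{k-1}\in\RP$ such that
\[
\delta\geqslant c\,\Big\|3\,dv_{g_0}+4\pi\sum_{i=1}^{k-1}\delta_{p_i}-\mu\Big\|^2_{X_{1/2}^*}.
\]
\end{theorem}

\subsection{Stability in the conformal class}
On a general surface we obtain a qualitative result. For $k=1,2$ it is contained in \cite[Theorem 1.9 and Section 5]{KNPS}.

\begin{theorem}\label{thm:qual}
Let $M\neq\Sp$, $g\in\mC$ and $k\geqslant1$. Let $\mu_n$ be admissible measures with $\lambda_k(\mu_n)=2$ and $\bar\lambda_k(\mu_n)\to\Lambda_k$. Then, along a subsequence,
\[
\mu_n\wto dv_{g_*}+4\pi\sum_{i=1}^{k-l}\delta_{p_i},
\]
where $1\leqslant l\leqslant k$, $\Lambda_k=\Lambda_l+8\pi(k-l)$, and $g_*$ is a $\bar\lambda_l$-conformally maximal metric with $\lambda_l(M,g_*)=2$. If $l=k$, the convergence is strong in $W^{-1,2}(g)$.
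\end{theorem}

Theorem \ref{thm:qual} is proved in Section \ref{sec:qual}. Its weak convergence part is close to the bubbling analysis in \cite{Pet2,KNPP2,Vin1}. The regularity of maximal and stationary measures has been studied in \cite{KS1,AS,Vin3}, and weak-$*$ stability is discussed in \cite{Vin3}. We give complete proofs, since we need to handle arbitrary maximizing sequences and arbitrary nonatomic limits. We do not obtain a rate of convergence in a general conformal class, and the two open problems stated in \cite{KNPS} are not settled here.

\subsection{Ideas of the proofs}
The starting point is \cite[Lemma 2.1]{KNPS}: if a sphere-valued map $u$ is orthogonal to the first $k$ eigenfunctions of $\mu$ and its energy is at most the maximal value, then the deficit controls the distance from $2\mu$ to the energy density of $u$. In \cite{KNPS} such maps come from explicit families or from the min-max characterization of \cite{KS1}, and these cover only $k\leqslant2$.

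For the qualitative theory we replace the min-max characterization by convex duality (Proposition \ref{prop:dual}), which works for every $k$. This is a global version of the Hahn--Banach argument used for extremal metrics, see \cite{EI}. The use of trace class operators in this context is due to Vinokurov \cite{Vin2}.

For the quantitative theory we construct $u$ by hand. As in the work of Brezis and Coron \cite{BC}, it is essentially a sum of bubbles, and as in \cite{BE}, their parameters are fixed by orthogonality conditions. Two bubbles at the least distance are folded onto each other, in the spirit of Nadirashvili's argument \cite{Nad}, and this lowers the energy. Every other bubble is sent into two new dimensions of the target, so that it does not interact with the rest to leading order. The construction applies uniformly to all bubble trees.

\subsection{Plan of the paper}
Section \ref{sec:qual} contains the key lemma, the dual characterization of $\Lambda_k$ and the qualitative theory. Comparison maps are constructed in Section \ref{sec:maps} and applied in Section \ref{sec:proofs}. Section \ref{sec:sharp} deals with optimality.

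\section{Qualitative stability}\label{sec:qual}

\subsection{Key lemma}
Given a finite measure $\mu$ on $M$, define
\[
Q_\mu(f,f')=\int\langle df,df'\rangle-2\int ff'\,d\mu,\qquad Q_\mu(f)=Q_\mu(f,f),
\]
on Lipschitz functions. For vector-valued functions we sum over the components. Let $\ind\mu$ be the maximal dimension of a space on which $Q_\mu$ is negative definite. By approximation, it can be computed using smooth functions. If $\mu$ is admissible and $\lambda_k(\mu)=2$, then $\ind\mu\leqslant k$.

The following variant of \cite[Lemma 2.1]{KNPS} does not refer to eigenfunctions.

\begin{lemma}\label{lem:key}
Let $Q$ be a symmetric bilinear form of index at most $k$ on a space of functions. Suppose that $Q(\sum_{i=1}^kc_i\chi_i)\leqslant-\kappa|c|^2$ for some $\chi_1,\dots,\chi_k$, some $\kappa>0$ and all $c\in\R^k$. Put
\[
q(f)=(Q(f,\chi_i))_{i=1}^k,\qquad \widetilde Q(f)=Q(f)+\kappa^{-1}|q(f)|^2.
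\]
Then $\widetilde Q\geqslant0$, and for vector-valued $u,u'$ one has
\begin{equation}\label{eq:key}
|Q(u,u')|\leqslant\widetilde Q(u)^{1/2}\widetilde Q(u')^{1/2}+\kappa^{-1}|q(u)||q(u')|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f_0=\sum c_i\chi_i$ be the $Q$-orthogonal projection of $f$ onto the span of the $\chi_i$. The index bound gives $Q(f-f_0)\geqslant0$. Also $\kappa|c|^2\leqslant-Q(f_0)\leqslant|c||q(f)|$, so $-Q(f_0)\leqslant\kappa^{-1}|q(f)|^2$. Thus $\widetilde Q\geqslant0$, and \eqref{eq:key} follows from the Cauchy--Schwarz inequality for $\widetilde Q$.
\end{proof}

\subsection{Dual characterization}

\begin{proposition}\label{prop:dual}
Let $E\subset W^{1,2}(M)$ be a closed subspace of codimension $l$ with $1\notin E$. Then there is a map $u=(u_1,u_2,\dots)\in W^{1,2}(M,\ell^2)$ with all $u_i\in E$, such that $|u|\geqslant1$ almost everywhere and $\int|du|^2\leqslant\Lambda_l$.
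\end{proposition}

\begin{proof}
Fix $g\in\mC$. Since $1\notin E$, the Dirichlet integral is an equivalent Hilbert norm on $E$. Let $\mathcal T$ be the set of nonnegative trace class operators on $E$ with trace at most $\Lambda_l$. It is convex and weak-$*$ compact. For $T=\sum u_i\otimes u_i\in\mathcal T$ put $\rho_T=\sum u_i^2\in L^1$.

If $w\in L^\infty$, then $\int w\rho_T\,dv_g=\tr(K_wT)$, where $K_w$ is the compact operator associated with the form $\int wf^2dv_g$. Hence $T\mapsto\rho_T$ is well defined, affine, and continuous into $L^1$ with the weak topology. It follows that
\[
\mathcal K=\{\rho\in L^1:\ \rho\leqslant\rho_T\text{ for some }T\in\mathcal T\}
\]
is convex and closed. We have to show that $1\in\mathcal K$.

Suppose not. The Hahn--Banach theorem gives $w\in L^\infty$ with $\sup_{\rho\in\mathcal K}\int w\rho\,dv_g<\int w\,dv_g$. Necessarily $w\geqslant0$, and
\[
\Lambda_l\sup_{f\in E\setminus\{0\}}\frac{\int wf^2dv_g}{\int|df|^2}<\int w\,dv_g.
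\]
Since $W^{1,2}\subset L^4$, this inequality survives small perturbations of $w$ in $L^2$. So we may take $w$ smooth and positive. The max-min principle then gives $\bar\lambda_l(M,wg)>\Lambda_l$, which is impossible.
\end{proof}

\subsection{Maximal measures}
For a finite set $Z\subset M$ and small $r>0$, let $\zeta_{Z,r}\colon M\to[0,1]$ be the logarithmic cut-off that vanishes on the $r^2$-neighbourhood of $Z$ and equals $1$ outside the $r$-neighbourhood. Its Dirichlet integral tends to zero with $r$.

\begin{proposition}\label{prop:rigid}
Let $\nu\neq0$ be a finite nonatomic measure with $\ind\nu=l<\infty$. Then $l\geqslant1$ and $2\nu(M)\leqslant\Lambda_l$. In the case of equality, $2\nu=|du|_g^2dv_g$ for a smooth harmonic map $u$ into a finite-dimensional sphere, and $\nu$ is the area measure of a $\bar\lambda_l$-conformally maximal metric with $\lambda_l=2$.
\end{proposition}

\begin{proof}
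\emph{Step 1: local positivity} (cf.\ \cite{KNPP2,Vin2}). Every $p\in M$ has a neighbourhood $B$ such that $Q_\nu\geqslant0$ on $C_c^\infty(B)$. Otherwise, every disk around $p$ supports some $f$ with $Q_\nu(f)<0$. Since $\nu(\{p\})=0$, also $Q_\nu(\zeta_{p,r}f)<0$ for small $r$. Repeating this in smaller and smaller disks, we get infinitely many such functions with disjoint supports, a contradiction.

A partition of unity $\sum\eta_i^2=1$ now gives $\int f^2d\nu\leqslant C\|f\|^2_{W^{1,2}(g)}$. Thus $Q_\nu$ extends to $W^{1,2}$, and there is a bounded trace map $W^{1,2}(M,\ell^2)\to L^2(\nu,\ell^2)$. By smooth approximation and weak continuity, the trace commutes with composition with Lipschitz maps.

\emph{Step 2: the inequality.} We have $Q_\nu(1)<0$. Choose an $l$-dimensional space containing $1$ on which $Q_\nu$ is negative definite, and let $E$ be its $Q_\nu$-orthogonal complement. Then $Q_\nu\geqslant0$ on $E$. Let $u$ be given by Proposition \ref{prop:dual}. By Step 1, $|u|\geqslant1$ also $\nu$-almost everywhere, so
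\[
0\leqslant Q_\nu(u)\leqslant\Lambda_l-2\nu(M).
\]

Assume from now on that $2\nu(M)=\Lambda_l$. Then $|u|=1$ $\nu$-almost everywhere, and $Q_\nu(u_i)=0$ for all $i$. Hence each $u_i$ lies in the kernel of $Q_\nu$, that is, $\Delta u=2u\nu$. Testing with $u-u/|u|$, which vanishes $\nu$-almost everywhere, gives
\[
\int\big(1-|u|^{-1}\big)|du|^2+|u|^{-1}\big|d|u|\big|^2=0.
\]
So $|u|\equiv1$. Testing with $\varphi u$, $\varphi\in C^\infty(M)$, we get $2\nu=|du|_g^2dv_g$.

\emph{Step 3: regularity} (cf.\ \cite{KS2}). Let $B_r$ be a small coordinate disk on which Step 1 applies, and let $A=B_r\setminus B_{r/2}$. Denote by $a$ the mean of $u$ over $A$, and put $z=u-a$. Take $\eta\in C_c^\infty(B_r)$ with $0\leqslant\eta\leqslant1$, $\eta=1$ on $B_{r/2}$ and $|d\eta|\leqslant4/r$. Since $2\langle u,z\rangle=|z|^2+1-|a|^2$, testing with $\eta^2z$ gives
\[
\int|d(\eta z)|^2-\int|z|^2|d\eta|^2=\int\eta^2|z|^2d\nu+(1-|a|^2)\int\eta^2d\nu.
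\]
By Step 1, the first term on the right is at most $\frac12\int|d(\eta z)|^2$. The number $1-|a|^2$ is the mean of $|z|^2$ over $A$. The Poincar\'e inequality on $A$ therefore yields $\nu(B_{r/2})\leqslant C\nu(A)$. By hole filling, $\nu(B_r)\leqslant Cr^\theta$ for some $\theta>0$, uniformly in the centre.

For a measure with such decay the map $W^{1,2}\to L^2(\nu)$ is compact \cite[Section 11.9]{Maz}. Thus the kernel of $Q_\nu$ is finite-dimensional, and $u$ is a weakly harmonic map into a finite-dimensional sphere. It is smooth by H\'elein's theorem \cite{Hel}. The metric $\frac12|du|_g^2g$ has exactly $l$ eigenvalues below $2$, and $2$ is an eigenvalue. This completes the proof.
\end{proof}

\subsection{Bubble decomposition}
Say that a sequence of measures $\mu_n$ \emph{splits into $m$ pieces} if there are Lipschitz functions $f_n^1,\dots,f_n^m\colon M\to[0,1]$ with disjoint supports such that $\int|df^i_n|^2\to0$ and $\liminf\int(f_n^i)^2d\mu_n>0$. This is the case if the weak limit of $\mu_n$ has $m$ atoms $p_i$: take $f_n^i=1-\zeta_{p_i,r_n}$ with $r_n\to0$ slowly. If $\ind\mu_n\leqslant k$, then no subsequence splits into $k+1$ pieces.

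Two sequences $T_n,T_n'$ of conformal automorphisms of $\Sp$ \emph{diverge} if $T'_nT_n^{-1}$ leaves every compact set. Then, along a subsequence, there are points $y,y'$ such that $T_n'T_n^{-1}\to y'$ locally uniformly away from $y$, and $T_n(T_n')^{-1}\to y$ locally uniformly away from $y'$.

\begin{lemma}\label{lem:profiles}
Let $\mu_n$ be nonatomic measures of bounded mass on $\Sp$, no subsequence of which splits into $k+1$ pieces. Along a subsequence, there are pairwise diverging automorphisms $T_n^1,\dots,T_n^m$, $0\leqslant m\leqslant k$, with the following properties.
\begin{itemize}
\item[(i)] The weak limit of $(T_n^j)_*\mu_n$ has a nonzero nonatomic part $\nu^j$, and $\mu_n(\Sp)\to\sum_j\nu^j(\Sp)$.
\item[(ii)] There are $\zeta_n^j\colon\Sp\to[0,1]$ with disjoint supports and $\int|d\zeta^j_n|^2\to0$, such that $Q_{\mu_n}(\zeta_n^j\cdot f\circ T_n^j)\to Q_{\nu^j}(f)$ for all $f\in C^\infty(\Sp)$.
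\end{itemize}
\end{lemma}

\begin{proof}
Consider any pairwise diverging $T_n^1,\dots,T_n^m$ for which the limits have nonzero nonatomic parts $\nu^j$. Let $Z_j$ consist of the atoms of the $j$-th limit, of which there are at most $k$, and of the limit points of $T_n^j(T_n^i)^{-1}$, $i\ne j$. For fixed $r$ and large $n$, the functions $\zeta_{Z_j,r}\circ T_n^j$ have disjoint supports. Letting $r=r_n\to0$ slowly, we obtain $\zeta_n^j$ such that $(T_n^j)_*((\zeta_n^j)^2\mu_n)\wto\nu^j$. This gives (ii) and shows that $m\leqslant k$.

Choose the subsequence and the family so that $m$ is maximal. Put $\rho_n=(1-\sum_j(\zeta_n^j)^2)\mu_n$. It remains to prove that $\rho_n(\Sp)\to0$.

Call a sequence of measures \emph{atomic} if, for any automorphisms $T_n$, all subsequential limits of its images under $T_n$ are purely atomic. The sequence $\rho_n$ is atomic. Indeed, if $T_n$ stays at a bounded distance from some $T_n^j$, this follows from the choice of $\zeta_n^j$. If $T_n$ diverges from all $T_n^j$, it follows from the maximality of $m$.

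We claim that, for every $N$, an atomic sequence of nonatomic measures with masses bounded below has a subsequence splitting into $N$ pieces. For $N=1$ take $f^1_n=1$. Assume the claim for $N$. By Hersch's lemma \cite{Her} we may suppose that the measures have centre of mass at the origin. Their limit is then purely atomic and has at least two atoms $x,y$. Let $f_n^x=1-\zeta_{x,r_n}$ and $f_n^y=1-\zeta_{y,r_n}$, with $r_n\to0$ slowly. The restrictions of the measures to $\{f_n^x=1\}$ form an atomic sequence with masses bounded below. So a subsequence splits into $N$ pieces, by means of some $f_n^1,\dots,f_n^N$. The functions $f_n^if_n^x$ and $f_n^y$ then give $N+1$ pieces.

Since $\rho_n\leqslant\mu_n$, the claim with $N=k+1$ shows that $\rho_n(\Sp)\to0$.
\end{proof}

For a round metric $g_j$ we write $dv_j=dv_{g_j}$, and $\Phi_j$ denotes an isometry $(\Sp,g_j)\to(\Sp,g_0)\subset\R^3$.

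\begin{proposition}\label{prop:bubbles}
Let $\mu_n$ be admissible, with $\lambda_k(\mu_n)=2$ and $\bar\lambda_k(\mu_n)\to\Lambda_k$. Along a subsequence, the following holds with round metrics $g_j$ depending on $n$.
\begin{itemize}
\item[(i)] If $M=\Sp$, there are $g_1,\dots,g_k$ with mutual distances tending to infinity such that $\lim(\Phi_j)_*\mu_n\geqslant dv_0$ for each $j$.
\item[(ii)] If $M=\RP$, the lifted measures satisfy $\lim\mu_n\geqslant3\,dv_0$. There are $g_1,\dots,g_{k-1}$ such that $\lim(\Phi_j)_*\mu_n\geqslant dv_0$, and the mutual distances between $g_0$, $g_j$, $\iota^*g_j$ tend to infinity.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:bubbles} and Theorem \ref{thm:qual}]
Let first $M=\Sp$, and apply Lemma \ref{lem:profiles}. Part (ii) of the lemma gives $\sum\ind\nu^j\leqslant k$. By Proposition \ref{prop:rigid} and \eqref{eq:values},
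\[
8\pi k=2\sum\nu^j(\Sp)\leqslant8\pi\sum\ind\nu^j\leqslant8\pi k.
\]
So each $\nu^j$ realizes equality in Proposition \ref{prop:rigid}. By (R), it has index one and is the area measure of a round metric. Hence $m=k$, and part (i) follows after composing each $T_n^j$ with a fixed automorphism.

Now let $M\neq\Sp$. Along a subsequence, $\mu_n\wto\nu^0+\sum_{p\in Z}w_p\delta_p$, where $Z$ is finite and $\nu^0$ is nonatomic. Let $r_n\to0$ slowly, and put $\xi_n^p=1-\zeta_{p,r_n^3}$. The restriction $\mu_n^p$ of $\mu_n$ to $\{\xi_n^p=1\}$ has mass tending to $w_p$. We regard it as a measure on $\Sp$ by means of a conformal chart at $p$. If $f_n$ are uniformly bounded functions on $\Sp$ with bounded Dirichlet integrals, then multiplication by $\xi_n^p$ increases the Dirichlet integral by at most $o(1)$, and
\[
Q_{\mu_n}(\xi_n^pf_n)\leqslant Q_{\mu_n^p}(f_n)+o(1).
\]
In particular, Lemma \ref{lem:profiles} applies to $\mu_n^p$ and produces measures $\nu^{p,j}$. Moreover, $Q_{\mu_n}(\zeta_{Z,r_n}f)\to Q_{\nu^0}(f)$ for $f\in C^\infty(M)$, and $\zeta_{Z,r_n}$ and the $\xi_n^p$ have disjoint supports. Therefore $l+\sum\ind\nu^{p,j}\leqslant k$, where $l=\ind\nu^0$. With the convention $\Lambda_0=0$, Proposition \ref{prop:rigid} and \eqref{eq:gaps} give
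\[
\Lambda_k=2\nu^0(M)+2\sum\nu^{p,j}(\Sp)\leqslant\Lambda_l+8\pi(k-l)\leqslant\Lambda_k.
\]
Equality holds throughout, and $l\geqslant1$ by \eqref{eq:gaps}. Thus there are $k-l$ measures $\nu^{p,j}$, all of them round, and $\nu^0=dv_{g_*}$ is as in Theorem \ref{thm:qual}.

If $M=\RP$, then (R) gives $l=1$ and $g_*=3g_0$. Using local inverses of the covering map as charts, we obtain part (ii). Here the required divergence follows from Lemma \ref{lem:profiles} and from the fact that the bubbles of $\mu_n^p$ concentrate at the chosen lift of $p$.

Finally, suppose that $l=k$. Let $u$ be the harmonic map with $2\nu^0=|du|_g^2dv_g$, and let smooth functions $\chi_1,\dots,\chi_k$ span a space on which $Q_{\nu^0}$ is negative definite. By weak convergence, Lemma \ref{lem:key} applies to $Q=Q_{\mu_n}$ with a fixed $\kappa$, and $q(u)\to0$, $\widetilde Q(u)\to0$. Put $S_n=\|\mu_n-\nu^0\|_{W^{-1,2}(g)}<\infty$. For $\|\varphi\|_{W^{1,2}(g)}=1$ we have
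\[
Q(u,\varphi u)=-2\int\varphi\,d(\mu_n-\nu^0),\qquad Q(\varphi u)\leqslant C,\qquad |q(\varphi u)|\leqslant C(1+S_n).
\]
So \eqref{eq:key} yields $S_n\leqslant o(1)(1+S_n)$, that is, $S_n\to0$.
\end{proof}

\section{Quantitative stability I: comparison maps}\label{sec:maps}

From now on all objects depend on an index $n\to\infty$, which we suppress, and we pass to subsequences freely. The constants $C,c>0$ do not depend on $n$. A \emph{configuration} is a family of a fixed finite number of round metrics $g_j$ such that
\[
L=\min_{i\neq j}d_{ij}\to\infty,\qquad\text{where } d_{ij}=d(g_i,g_j).
\]
We put $\eps=e^{-L}$.

\subsection{Round metrics}
For a point $x$ of a unit sphere and $t\geqslant0$, let $\Phi_{x,t}$ be the dilation of that sphere which fixes $\pm x$ and has conformal factor
\[
\omega(y)=(\cosh t-\langle x,y\rangle\sinh t)^{-1}.
\]
It satisfies $|\Phi_{x,t}(y)-\Phi_{x,t}(y')|^2=\omega(y)\omega(y')|y-y'|^2$. Every round metric is of the form $\Phi_{x,t}^*g_0$, where $t$ is its distance from $g_0$. If $g_i=\Phi_{x_i,t_i}^*g_0$ and $g_j=\Phi_{x_j,t_j}^*g_0$, the hyperbolic law of cosines reads
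\begin{equation}\label{eq:cos}
\cosh d_{ij}=\cosh t_i\cosh t_j-\langle x_i,x_j\rangle\sinh t_i\sinh t_j.
\end{equation}

Given $g_i,g_j$ at distance $d$, there are conformal cylindrical coordinates $(s,\theta)$ in which, up to orthogonal transformations of $\R^3$,
\[
\Phi_i=(e^{\mathrm i\theta}\sech s,\ \tanh s),\qquad \Phi_j=(e^{\mathrm i\theta}\sech(s-d),\ \tanh(s-d)).
\]
In particular, $dv_i=\sech^2s\,ds\,d\theta$. We write $s=s_{ij}$, so that $s_{ji}=d-s_{ij}$. Let $n_{ij}$ be the value of $\Phi_i$ at $s=+\infty$, and $n_{ji}$ the value of $\Phi_j$ at $s=-\infty$. For maps $F,F'$, we denote by $\int dF\otimes dF'$ the matrix with entries $\int\langle dF^a,dF'^b\rangle$.

\begin{lemma}\label{lem:pair}
As $d\to\infty$, one has $|\Phi_j-n_{ji}|\leqslant2e^{s-d}$ and
\[
\int|\Phi_j-n_{ji}|^2dv_i\leqslant Cde^{-2d},\qquad \int d\Phi_i\otimes d\Phi_j=8\pi e^{-d}O_{ij}+o(e^{-d}),
\]
where $O_{ij}$ annihilates $n_{ji}$ and maps $n_{ji}^\perp$ isometrically onto $n_{ij}^\perp$. If $\Phi_i=\mathrm{id}$ and $\Phi_j=\Phi_{x,d}$, then $O_{ij}$ is the orthogonal projection onto $x^\perp$.
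\end{lemma}

\begin{proof}
The first two bounds follow from $|\Phi_j-n_{ji}|^2=4/(1+e^{-2(s-d)})$. The matrix equals $2\int\Phi_i\otimes\Phi_j\,dv_i$ and is diagonal in the above coordinates. By dominated convergence, each of its first two entries is
\[
2\pi\int\sech^3s\,\sech(s-d)\,ds=(4\pi+o(1))e^{-d}\int e^s\sech^3s\,ds=(8\pi+o(1))e^{-d}.
\]
Since $\int\Phi_i\,dv_i=0$ and $1+\tanh(s-d)=\frac12|\Phi_j-n_{ji}|^2$, the third entry is $O(de^{-2d})$.
\end{proof}

\subsection{Cut-off functions}

\begin{lemma}\label{lem:cut}
To a configuration $(g_j')$ one can assign, equivariantly under conformal automorphisms, Lipschitz functions $\chi_j\colon\Sp\to[0,1]$ with disjoint sets $\{\chi_j>0\}$, such that the following holds for every configuration $(g_j)$ with $d(g_j,g_j')\leqslant1$ and all $i\neq j$.
\begin{itemize}
\item[(a)] $\int|d\chi_j|^2\to0$ and $\int\varphi^2|d\chi_j|^2\leqslant C\|\varphi\|^2_{W^{1,2}(g_j)}$.
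\item[(b)] The set $\{\chi_j<1\}$ is covered by a bounded number of $g_j$-disks of radius $C\eps^{1/3}$. Thus $v_j\{\chi_j<1\}\leqslant C\eps^{2/3}$. Also, $v_i\{\chi_j>0\}\leqslant C\eps$.
\item[(c)] Let $F$ be a uniformly Lipschitz function of $\Phi_i$, and let $\bar F$ be its mean with respect to $dv_j$. Then $|F-\bar F|\leqslant C\sqrt\eps$ on $\{\chi_j>0\}$, and $\int|F-\bar F|^2dv_j\leqslant CL\eps^2$.
\end{itemize}
\end{lemma}

\begin{proof}
These properties are stable under moving the metrics by a bounded distance, so we may take $g_j=g_j'$. Let $\vartheta$ be the continuous function that equals $1$ on $(-\infty,\frac13]$, vanishes on $[\frac12,\infty)$ and is affine in between. Put
\[
\chi_j=\prod_{i\neq j}\vartheta(s_{ji}/L).
\]
On $\{\chi_j>0\}$ we have $s_{ji}<L/2$, and hence $s_{ij}>d_{ij}-L/2\geqslant L/2$. This gives the disjointness and (b). Together with Lemma \ref{lem:pair}, it also gives (c).

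The gradient of $\vartheta(s_{ji}/L)$ is supported in $\{L/3\leqslant s_{ji}\leqslant L/2\}$ and has length $6/L$ in the cylindrical metric. So (a) follows from the bound
\[
\int_0^{2\pi}\varphi^2(s,\theta)\,d\theta\leqslant C(1+s)\|\varphi\|^2_{W^{1,2}(g_j)},\qquad s=s_{ji}\geqslant0,
\]
which is obtained by integrating $\partial_s\varphi$ and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Gluing}\label{sec:glue}
Consider a configuration $g_0,g_1,\dots,g_m$ that contains the standard metric, together with cut-offs as in Lemma \ref{lem:cut}. We take $\Phi_0=\mathrm{id}$, $t_0=0$ and $\Phi_j=\Phi_{x_j,t_j}$, ordered so that $t_1\leqslant\dots\leqslant t_m$. Put
\[
V_j=\Phi_j+x_j,\qquad j\geqslant1.
\]
Fix $\beta\in\{1,3\}$ and a large $N$. Let $U_0$ be a smooth map to the unit sphere of $\R^N$, bounded in $C^2$. We set
\[
G=\beta g_0+\sum_{j\geqslant1}g_j,\qquad \|\cdot\|=\|\cdot\|_{W^{1,2}(G)},\qquad \tau=\|\Delta_{g_0}U_0-2\beta U_0\|_{L^2(g_0)}.
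\]

Starting from $w_0=U_0$, define recursively
\begin{equation}\label{eq:rec}
p_j=\frac{w_{j-1}(x_j)}{|w_{j-1}(x_j)|},\qquad w_j=w_{j-1}+R_jV_j,
\end{equation}
where $R_j\colon\R^3\to\R^N$ is any linear isometry with $R_j(-x_j)=p_j$. Put $U_j=R_j\Phi_j=R_jV_j+p_j$ and $w=w_m$. Let $m_j$ be the mean of $w-U_j$ with respect to $dv_j$.

\begin{lemma}\label{lem:match}
The recursion \eqref{eq:rec} is well defined, $|w|=1+O(\sqrt\eps)$ uniformly, and $|m_j|\leqslant C\sqrt\eps$ for $0\leqslant j\leqslant m$. Moreover, $\int|V_j|\,dv_i\leqslant C\sqrt\eps$ for $i<j$.
\end{lemma}

\begin{proof}
Let $h_j=e^{-t_j}$, and let $\omega_j$ be the conformal factor of $\Phi_j$. For $j\geqslant1$ we have $\omega_j(-x_j)=h_j$ and $\omega_j(y)^{-1}\geqslant\frac12|y-x_j|^2\sinh t_j$. Hence
\begin{equation}\label{eq:V}
|V_j(y)|\,|y-x_j|\leqslant Ch_j.
\end{equation}
Let $i<j$. Since $\omega_i\leqslant1/h_i\leqslant1/h_j$, it follows that
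\[
|V_j(y)|^2|\Phi_i(y)-\Phi_i(x_j)|^2\leqslant Ch_j\omega_i(x_j).
\]
On the other hand, by \eqref{eq:cos},
\[
\cosh d_{ij}=\frac{\sinh t_j}{\omega_i(x_j)}+h_j\cosh t_i\leqslant\frac1{2h_j\omega_i(x_j)}+1.
\]
Thus $h_j\omega_i(x_j)\leqslant C\eps$, and we arrive at the pointwise estimate
\begin{equation}\label{eq:point}
|V_j(y)|\,|\Phi_i(y)-\Phi_i(x_j)|\leqslant C\sqrt\eps,\qquad i<j,\quad y\in\Sp.
\end{equation}
The function $y\mapsto|y-y_0|^{-1}$ is integrable on the unit sphere. Therefore \eqref{eq:point} gives
\begin{equation}\label{eq:L1}
\int|V_j|\,dv_i+\int|\Phi_i-\Phi_i(x_j)|\,dv_j\leqslant C\sqrt\eps,\qquad i<j.
\end{equation}

Suppose that $|w_{j-1}|=1+O(\sqrt\eps)$. Then $p_j$ is defined, and
\begin{equation}\label{eq:wp}
|w_{j-1}-p_j|\leqslant C\sqrt\eps+C\sum_{i<j}|\Phi_i-\Phi_i(x_j)|.
\end{equation}
Since $|p_j+R_jV_j|=|p_j|=1$, we have $|w_j|^2-|w_{j-1}|^2=2\langle w_{j-1}-p_j,R_jV_j\rangle$. This is $O(\sqrt\eps)$ by \eqref{eq:point} and \eqref{eq:wp}, which completes the induction. Finally,
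\[
w-U_j=(w_{j-1}-p_j)+\sum_{l>j}R_lV_l,
\]
where the first term is absent for $j=0$. The bound on $m_j$ now follows from \eqref{eq:L1} and \eqref{eq:wp}.
\end{proof}

The \emph{comparison map} and the total \emph{interaction} are defined by
\[
u=\frac{\tilde u}{|\tilde u|},\quad\text{where }\ \tilde u=w-\sum_{j=0}^m\chi_jm_j,\qquad\quad I=\sum_{i<j}\int\langle dU_i,dU_j\rangle.
\]

\begin{proposition}\label{prop:glue}
For all $j$ and all Lipschitz functions $\varphi$,
\begin{gather}
\int|du|^2=\int|dU_0|^2+8\pi m-2I+o(\eps+\tau^2),\label{eq:energy}\\
\int\varphi^2|du|^2\leqslant\sum_i\int\varphi^2|dU_i|^2+o(1)\|\varphi\|^2,\label{eq:mult}\\
\Big|\int\varphi|du|^2-2\int\varphi\,dv_G\Big|\leqslant(o(\sqrt\eps)+C\tau)\|\varphi\|,\label{eq:density}\\
\|\chi_j(u-U_j)\|+\|\chi_j(u-U_j)\|_{L^\infty}\leqslant C\sqrt\eps,\label{eq:close}\\
\Big|\int\chi_j(u-U_j)\,dv_G\Big|+\Big|\int\langle du,d\chi_j\rangle\Big|=o(\sqrt\eps).\label{eq:orth}
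\end{gather}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:structure}
u=\sum_jU_j+\psi,\qquad\text{with}\quad \|d\psi\|_{L^2}+\sum_j\|u-U_j\|_{L^2(g_j)}=o(\sqrt\eps).
\end{equation}
Up to a constant, $w-U_j$ equals $\sum_{i\neq j}U_i$. So Lemma \ref{lem:cut}(c) gives $\int|w-U_j-m_j|^2dv_j\leqslant CL\eps^2$. The difference $\tilde u-(w-m_j)$ is $O(\sqrt\eps)$ and vanishes where $\chi_j=1$. Hence $\|\tilde u-U_j\|_{L^2(g_j)}=o(\sqrt\eps)$. Also $\|d(\tilde u-w)\|_{L^2}=o(\sqrt\eps)$ by Lemma \ref{lem:cut}(a). This is \eqref{eq:structure} with $\tilde u$ in place of $u$.

Next, since $\langle U_j,dU_j\rangle=0$,
\[
|\tilde u|\,d|\tilde u|=\sum_j\langle\tilde u-U_j,dU_j\rangle+\langle\tilde u,d(\tilde u-w)\rangle.
\]
As $|dU_j|^2dv_0\leqslant C\,dv_j$, the right-hand side is $o(\sqrt\eps)$ in $L^2$. Moreover, $\big||\tilde u|-1\big|\leqslant|\tilde u-U_j|$ for each $j$, and
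\begin{equation}\label{eq:du}
|du|\leqslant\frac{|d\tilde u|}{|\tilde u|}\leqslant(1+o(1))\sum_j|dU_j|+C\sqrt\eps\sum_j|d\chi_j|.
\end{equation}
It follows that $\tilde u-u=(|\tilde u|-1)u$ has norm $\|\tilde u-u\|=o(\sqrt\eps)$. This proves \eqref{eq:structure}.

To prove \eqref{eq:energy}, note that $\langle u-U_j,U_j\rangle=-\frac12|u-U_j|^2$, and that $\Delta_{g_j}U_j=2U_j$ for $j\geqslant1$. Integrating by parts and using \eqref{eq:structure}, we get
\[
2I+\sum_j\int\langle d\psi,dU_j\rangle=\sum_j\int\langle d(u-U_j),dU_j\rangle=o(\eps)+o(\sqrt\eps)\tau.
\]
Substituting this into
\[
\int|du|^2=\sum_j\int|dU_j|^2+2I+2\sum_j\int\langle d\psi,dU_j\rangle+\int|d\psi|^2
\]
yields \eqref{eq:energy}.

For \eqref{eq:mult}, square \eqref{eq:du}. The terms with $d\chi_j$ are controlled by Lemma \ref{lem:cut}(a). For $i\ne j$, split the sphere into $\{\chi_j>0\}$ and its complement. By H\"older's inequality,
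\[
\int\varphi^2|dU_i||dU_j|\leqslant C\|\varphi\|^2_{L^4(g_j)}v_i\{\chi_j>0\}^{1/2}+C\|\varphi\|^2_{L^4(g_i)}v_j\{\chi_j<1\}^{1/2}.
\]
This is $o(1)\|\varphi\|^2$ by the Sobolev inequality on the unit sphere. So \eqref{eq:mult} holds, and in particular $\|\varphi u\|\leqslant C\|\varphi\|$.

Estimate \eqref{eq:density} now follows from \eqref{eq:structure}, the bound $|\langle U_j,u\rangle-1|\leqslant|u-U_j|$, and the identity
\[
\int\varphi|du|^2=\int\langle du,d(\varphi u)\rangle=\sum_j\int\varphi\langle\Delta_{g_j}U_j,u\rangle\,dv_j+\int\langle d\psi,d(\varphi u)\rangle.
\]

On $\{\chi_j>0\}$ we have $|u-U_j|\leqslant C\sqrt\eps$, by Lemmas \ref{lem:cut}(c) and \ref{lem:match}. By \eqref{eq:structure} and Lemma \ref{lem:cut}(b), the integral of $|d(u-U_j)|^2$ over this set is at most $C\eps$. This gives \eqref{eq:close}.

The first term in \eqref{eq:orth} is $o(\sqrt\eps)$ by \eqref{eq:structure} and Lemma \ref{lem:cut}(b). For the second one, $\int\langle dU_i,d\chi_j\rangle=\int\chi_j\Delta_{g_i}U_i\,dv_i$ is $O(\eps)$ if $i\neq j$. If $i=j$, we may replace $\chi_j$ by $\chi_j-1$ and obtain $O(\eps^{2/3})$. The contribution of $\psi$ is $o(\sqrt\eps)$.
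\end{proof}

\subsection{Choice of the isometries}
In view of \eqref{eq:energy}, we want $I$ to be positive and of order $\eps$. Put $B_{ij}=\int dU_i\otimes d\Phi_j$ and $B_j=\sum_{i<j}B_{ij}$. These are linear maps $\R^3\to\R^N$, and
\[
I=\sum_{j\geqslant1}\langle B_j,R_j\rangle
\]
in terms of the Hilbert--Schmidt product. Note that $B_j$ does not depend on $R_j,\dots,R_m$.

We claim that
\begin{equation}\label{eq:Bx}
B_jx_j=o(\eps).
\end{equation}
Let $i<j$, and let $\bar V_j$ be the mean of $V_j$ with respect to $dv_i$. Since $\langle\Phi_j,x_j\rangle=\frac12|V_j|^2-1$, we have
\[
B_{ij}x_j=\frac12\int(|V_j|^2-|\bar V_j|^2)\,\Delta_{g_i}U_i\,dv_i.
\]
Here $|\bar V_j|\leqslant C\sqrt\eps$ by Lemma \ref{lem:match}, and $\|V_j-\bar V_j\|_{L^2(g_i)}\leqslant C\sqrt L\,\eps$ by Lemma \ref{lem:cut}(c). So $|B_{ij}x_j|\leqslant C(L\eps^2+\sqrt L\,\eps^{3/2})$, which proves \eqref{eq:Bx}.

Call $R_j$ \emph{free} if the plane $R_j(x_j^\perp)$ is orthogonal to the images of $U_0,\dots,U_{j-1}$. Since $p_j$ lies in the span of these images, a free choice is possible when $N$ is large. By \eqref{eq:Bx},
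\begin{equation}\label{eq:free}
\langle B_j,R_j\rangle=o(\eps)\quad\text{if $R_j$ is free.}
\end{equation}

\begin{proposition}\label{prop:gain}
\textup{(i)} Suppose that $t_1=L$ and that $U_0$ is the identity map of $\Sp\subset\R^3\subset\R^N$. Then the $R_j$ can be chosen so that $I=(16\pi+o(1))\eps$.

\textup{(ii)} Suppose that the configuration consists of $g_0$ and of pairs $g_j$, $g_{j'}=\iota^*g_j$, and that the cut-offs have the same symmetry. Suppose that $U_0$ is even and converges in $C^2$ to an immersion. Then, along a subsequence, the $R_j$ can be chosen so that $u$ is even and $I\geqslant c\eps$.
\end{proposition}

\begin{proof}
(i) Let $R_1$ be the reflection of $\R^3$ across $x_1^\perp$. Then $R_1(-x_1)=x_1=p_1$, and $\langle B_1,R_1\rangle=(16\pi+o(1))\eps$ by Lemma \ref{lem:pair}. Take all the other $R_j$ free and apply \eqref{eq:free}.

(ii) Order the indices as $0,1,1',2,2',\dots$, so that $x_{j'}=-x_j$. We always take $R_{j'}=-R_j$. Then $U_{j'}=U_j\circ\iota$. Since $V_j(-x_j)=0$, induction shows that $p_{j'}=p_j$ and that $w_{j'}$ is even. So this choice is allowed in \eqref{eq:rec}, and $u$ is even. As $d_{jj'}=2t_j\geqslant2L$, symmetry and Lemma \ref{lem:pair} give
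\[
I=2\sum_{j\text{ unprimed}}\langle B_j,R_j\rangle+o(\eps).
\]

By symmetry, there is an unprimed index $j$ such that $d_{ij}=L$ for some $i$ preceding $j$. Take all the other unprimed isometries free. It suffices to prove that the second singular value of $B_j$ is at least $c\eps$. Indeed, in that case, by \eqref{eq:Bx}, the compression $x_j^\perp\to p_j^\perp$ of $B_j$ has norm at least $c\eps-o(\eps)$. Its polar decomposition then provides $R_j$ with $\langle B_j,R_j\rangle\geqslant c\eps-o(\eps)$.

For $i\neq0$, the matrix $B_{ij}$ is described by Lemma \ref{lem:pair}. For $i=0$, expand $U_0$ at $x_j$ up to an error $O(|y-x_j|^2)$ and use $B_{0j}=2\int U_0\otimes\Phi_j\,dv_j$. The same lemma gives
\[
B_{0j}=8\pi e^{-t_j}\,dU_0(x_j)\,O_{0j}+o(e^{-t_j}).
\]
So in all cases the two largest singular values of $B_{ij}$ are comparable to $e^{-d_{ij}}$.

Call an index $i$ preceding $j$ \emph{close} if $d_{ij}-L$ stays bounded. We may assume that $d_{ij}-L\to\infty$ for the other indices, which then contribute $o(\eps)$ to $B_j$. If there is only one close index, we are done. Otherwise, let $l$ be the last close index and $i$ an earlier one.

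The indices $i$ and $l$ do not form an antipodal pair. If they did, one of $\langle x_i,x_j\rangle$, $\langle x_l,x_j\rangle$ would be nonpositive, and by \eqref{eq:cos} the corresponding distance would be at least $2L-C$. Hence the plane $P=R_l(x_l^\perp)$ is orthogonal to the range of $B_{ij}$ for every earlier close index $i$.

Now apply \eqref{eq:cos} with $g_l$ as the base point. Since $d_{ij}\leqslant L+C$ and $d_{li}+d_{lj}\geqslant2L$, we get $n_{li}-n_{lj}\to0$. Lemmas \ref{lem:pair} and \ref{lem:match} give $n_{li}+x_l\to0$. Therefore $n_{lj}+x_l\to0$, and the projection of $B_j$ onto $P$ equals $B_{lj}+o(\eps)$. This matrix has two singular values of order $\eps$, as required.
\end{proof}

\section{Quantitative stability II: proofs of the main results}\label{sec:proofs}

\subsection{Balancing}\label{sec:balance}
Let $\mu$ be a sequence of admissible measures on $\Sp$, or lifts of admissible measures on $\RP$, with $\lambda_k(\mu)=2$ and deficit $\delta\to0$. It suffices to prove the estimates along a subsequence of any such sequence. We treat the two surfaces simultaneously, with $\beta=1$ for $\Sp$ and $\beta=3$ for $\RP$.

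Let $(g_j')$ be the configuration provided by Proposition \ref{prop:bubbles}. In the case of $\RP$ it includes $g_0$ and the antipodal images. Let $\chi_j$ be its cut-offs. By Lemma \ref{lem:cut}(b), every weak limit of $(\Phi_j')_*(\chi_j^2\mu)$ is at least $dv_0$. For the base metric on $\RP$ it is at least $3\,dv_0$. These lower bounds already account for the total mass, and $\sum\chi_j\leqslant1$. Hence they are the limits of both $(\Phi_j')_*(\chi_j^2\mu)$ and $(\Phi_j')_*(\chi_j\mu)$.

Recall Hersch's lemma: a nonzero finite nonatomic measure on a sphere can be \emph{balanced}, that is, given zero centre of mass, by a dilation $\Phi_{x,t}$. If the measures converge to a balanced nonatomic measure, then $t\to0$. Indeed, $t\to\infty$ would send the centre of mass to the boundary of the ball, and a finite limit $t>0$ is excluded because $\langle\Phi_{x,t}(y),x\rangle<\langle y,x\rangle$ for $y\neq\pm x$. So for each bubble there is a round metric $g_j$ with
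\[
d(g_j,g_j')\to0,\qquad\int\chi_j\Phi_j\,d\mu=0.
\]

On $\Sp$, we apply a conformal automorphism and relabel the metrics as $g_0,\dots,g_{k-1}$, so that $d_{01}=L$. We take $U_0=\mathrm{id}$, so $\tau=0$. If $k=1$, we simply put $\eps=0$, $\chi_0=1$ and $u=U_0$. Then \eqref{eq:energy}--\eqref{eq:orth} are trivial.

On $\RP$, we keep $g_0$ and choose the other metrics symmetrically. Let $\Psi\colon\Sp\to\mathbb S^4$ be the Veronese map. It is an even immersion with $\Delta_{g_0}\Psi=6\Psi$, and the mean of $\Psi\otimes\Psi$ is $\frac15\mathrm{Id}$. By Hersch's lemma on $\mathbb S^4$, there is $U_0=\Phi_{x,r}\circ\Psi$ with $\int\chi_0U_0\,d\mu=0$ and $r\to0$. Then $\tau\leqslant Cr$. Expanding the conformal factor, as in \cite[Section 2.3]{KNPS}, we get
\begin{equation}\label{eq:veronese}
\int|dU_0|^2=6\int\omega(\Psi)^2dv_0=24\pi\Big(1-\frac25r^2+O(r^3)\Big).
\end{equation}

In both cases let $u$ be the comparison map given by Proposition \ref{prop:gain}. We have arranged that
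\begin{equation}\label{eq:balanced}
\int\chi_jU_j\,d\mu=0\qquad\text{for all } j.
\end{equation}

\subsection{The basic estimate}
Put $Q=Q_\mu$, $\sigma=\mu-dv_G$ and $S=\|\sigma\|_{W^{-1,2}(G)}<\infty$. On $\Sp$ we apply Lemma \ref{lem:key} with the $k$ functions $\chi_j$ and $\kappa=8\pi-o(1)$. On $\RP$ we apply it on the space of even functions, with the $k$ functions $\chi_0$ and $\chi_j+\chi_{j'}$. There $\kappa$ stays bounded away from zero, and all test functions $\varphi$ below are even.

By \eqref{eq:balanced} and \eqref{eq:orth},
\[
Q(u,\chi_j)=o(\sqrt\eps)-2\int\chi_j(u-U_j)\,d\sigma.
\]
The total variation of $\sigma$ is bounded, so \eqref{eq:close} gives
\begin{equation}\label{eq:qu}
|q(u)|\leqslant o(\sqrt\eps)+C\sqrt\eps\,\min\{1,S\}.
\end{equation}
Next, $Q(u)=\int|du|^2-2\mu(\Sp)$. By \eqref{eq:energy}, \eqref{eq:veronese} and Proposition \ref{prop:gain},
\begin{equation}\label{eq:Qu}
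Q(u)\leqslant\begin{cases}\delta-(32\pi-o(1))\eps&\text{on }\Sp,\\ 2\delta-c(\eps+r^2)&\text{on }\RP.\end{cases}
\end{equation}
In particular, $q(u)\to0$ and $\widetilde Q(u)\to0$.

Let $\varphi$ be smooth with $\|\varphi\|=1$. By \eqref{eq:mult} and Lemma \ref{lem:cut}(a), the norms $\|\varphi u\|$ and $\|\chi_j\varphi u\|$ are bounded. Hence $Q(\varphi u)\leqslant C$ and
\begin{equation}\label{eq:qv}
Q(\varphi u,\chi_j)=-2\int\chi_j\varphi u\,dv_G+o(1)+O(S).
\end{equation}
Thus $|q(\varphi u)|\leqslant C(1+S)$ and $\widetilde Q(\varphi u)\leqslant C(1+S)^2$. Moreover, by \eqref{eq:density},
\[
Q(u,\varphi u)=\int\varphi|du|^2-2\int\varphi\,d\mu=-2\int\varphi\,d\sigma+o(\sqrt\eps)+O(\tau).
\]
Inserting these bounds into \eqref{eq:key} and taking the supremum over $\varphi$, we find $S\leqslant o(1)(1+S)$. So $S\to0$.

Now \eqref{eq:qu} improves to $q(u)=o(\sqrt\eps)$. A second application of \eqref{eq:key} gives
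\begin{equation}\label{eq:basic}
\begin{gathered}
2S\leqslant\widetilde Q(u)^{1/2}\sup_{\|\varphi\|=1}\widetilde Q(\varphi u)^{1/2}+o(\sqrt\eps)+C\tau,\\
0\leqslant\widetilde Q(u)\leqslant Q(u)+o(\eps).
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm:sphere}}
We claim that $\widetilde Q(\varphi u)\leqslant1+o(1)$, uniformly in $\|\varphi\|=1$. Let $\varphi_K=\min\{|\varphi|,K\}$. Then $\|\varphi_K^2\|\leqslant2K$ and $\int\varphi^4dv_G\leqslant C$, so
\[
\int\varphi^2d\mu\geqslant\int\varphi_K^2\,d\mu\geqslant\int\varphi^2dv_G-CK^{-2}-2KS.
\]
Let $K\to\infty$ so slowly that $KS\to0$. Together with \eqref{eq:mult}, this shows that
\[
Q(\varphi u)=\int|d\varphi|^2+\int\varphi^2|du|^2-2\int\varphi^2d\mu\leqslant\int|d\varphi|^2+o(1).
\]
By \eqref{eq:qv}, \eqref{eq:close} and Lemma \ref{lem:cut}(b), we have $Q(\varphi u,\chi_j)=-2\int\varphi U_j\,dv_j+o(1)$. Bessel's inequality gives $|\int\varphi U_j\,dv_j|^2\leqslant\frac{4\pi}3\int\varphi^2dv_j$. Since $\kappa\to8\pi$,
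\[
\widetilde Q(\varphi u)\leqslant\int|d\varphi|^2+\frac23\int\varphi^2dv_G+o(1)\leqslant1+o(1),
\]
as claimed. Now \eqref{eq:basic} with $\tau=0$ yields $(4-o(1))S^2\leqslant Q(u)+o(\eps)$. By \eqref{eq:Qu},
\[
\delta\geqslant(1-o(1))(4S^2+32\pi\eps).
\]
Hence there is no sequence of counterexamples to \eqref{eq:main} with $\delta\to0$. \qed

\subsection{Proofs of Corollary \ref{cor:dirac} and Theorem \ref{thm:RP2}}
On $\RP$, the second line of \eqref{eq:basic} and \eqref{eq:Qu} give $\eps+r^2+\widetilde Q(u)\leqslant C\delta$. The first line then gives $S^2\leqslant C\delta$. This proves the first assertion of Theorem \ref{thm:RP2}.

It remains to pass to Dirac measures. If $\delta\geqslant\delta_0$, the estimates are trivial, because all the measures involved have bounded mass. So let $\delta<\delta_0$, with $\delta_0$ small. On $\Sp$, choose $\Phi$ so that one of the $k$ round metrics becomes $g_0$.

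On either surface, the remaining metrics have the form $\Phi_{x_j,t_j}^*g_0$ with $e^{-t_j}\leqslant C\delta$. By \eqref{eq:V},
\[
\Big|\int\varphi\,dv_j-4\pi\varphi(x_j)\Big|\leqslant C\|\varphi\|_{C^\alpha}e^{-\alpha t_j}\int|V_j|^{-\alpha}dv_j\leqslant C\delta^\alpha\|\varphi\|_{C^\alpha}.
\]
Also $\|\varphi\|_{W^{1,2}(G)}\leqslant C\|\varphi\|_{X_\alpha}$, since the area of $G$ is fixed. Taking the points $x_j$ as the $p_j$, we see that the distance in $X_\alpha^*$ is at most $C(\delta^{1/2}+\delta^\alpha)\leqslant C\delta^{1/\gamma}$. \qed

\section{Sharpness of the quantitative stability estimates}\label{sec:sharp}

\subsection{Lower bounds for sums of bubbles}
Let $H=W^{1,2}(\Sp)/\R$, equipped with the Dirichlet norm. For a smooth positive measure $\nu$, let $K_\nu$ be the compact operator on $H$ associated with the form $K_\nu(f)=2\min_{a\in\R}\int(f-a)^2d\nu$. Its norm is $2/\lambda_1(\nu)$. Restricting to functions with zero mean with respect to each $\nu_j$ shows that
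\begin{equation}\label{eq:sum}
\frac2{\lambda_k(\nu_1+\dots+\nu_k)}\leqslant\Big\|\sum_jK_{\nu_j}\Big\|.
\end{equation}

Conformal automorphisms act on $H$ by isometries, and a sequence of them leaving every compact set tends weakly to zero. Suppose that $K_j$ is obtained from a fixed nonnegative compact operator $K$ by conjugation with $\Phi_j$, where $(g_j)$ is a configuration. Then $\|K_i^{1/2}K_j^{1/2}\|\to0$ for $i\neq j$, and hence
\begin{equation}\label{eq:AO}
\Big\|\sum_jK_j\Big\|\leqslant\|K\|+o(1).
\end{equation}

Let $x=(0,0,1)$. A configuration is called \emph{axial} if $\Phi_j=\Phi_{x,t_j}$ for all $j$.

\begin{proposition}\label{prop:examples}
Let $g_1,\dots,g_k$, $k\geqslant2$, be a configuration, and let $G=\sum g_j$.
\begin{itemize}
\item[(i)] One has $8\pi k-\bar\lambda_k(dv_G)\leqslant C\eps$.
\item[(ii)] Let the configuration be axial, with $(t_j)=(0,L,3L,5L,\dots)$. Put $b(y)=\frac32(5y_3^2-3)$ and
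\[
\mu=dv_G+\eps\,(b\circ\Phi_1)\,dv_1+\eps\,(b\circ\Phi_2)\,dv_2.
\]
Then $8\pi k-\bar\lambda_k(\mu)\leqslant(32\pi+o(1))\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f$ have zero mean with respect to every $dv_j$. Such functions form a space of codimension $k$. Write $f=\sum e_j+\psi$, where $e_j=\langle c_j,\Phi_j\rangle$ and $\psi$ is orthogonal in $H$ to the components of all $\Phi_j$. By Lemma \ref{lem:pair}, $|c|^2\leqslant C\int|df|^2$. With $f_j=f-e_j$, a direct expansion gives
\[
Q_{dv_G}(f)=\int|d\psi|^2-2\sum_j\int f_j^2dv_j-\sum_{i\neq j}\int\langle de_i,de_j\rangle.
\]
Here $2\int f_j^2dv_j=K_{dv_j}(\psi+\sum_{i\ne j}e_i)$. On spherical harmonics of degree at least two, $K_{dv_0}$ has norm $\frac13$. So \eqref{eq:AO} gives $\sum_jK_{dv_j}(\psi)\leqslant(\frac13+o(1))\int|d\psi|^2$. By Lemma \ref{lem:pair}, $K_{dv_j}(e_i)=o(\eps)|c|^2$ for $i\ne j$. Therefore
\begin{equation}\label{eq:fj}
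2\sum_j\int f_j^2dv_j\leqslant\frac12\int|d\psi|^2+o(\eps)|c|^2.
\end{equation}
Using Lemma \ref{lem:pair} once more, we get $Q_{dv_G}(f)\geqslant-C\eps\int|df|^2$. Thus $\lambda_k(dv_G)\geqslant2-C\eps$, which proves (i).

In (ii), let $c_j'$ be the projection of $c_j$ onto $x^\perp$. One has
\[
\int b\,dv_0=-8\pi,\qquad\int b\,\langle c_j,y\rangle^2dv_0=-4\pi|c_j'|^2,
\]
and $\sum_{i\neq j}\int\langle de_i,de_j\rangle=16\pi\eps\langle c_1',c_2'\rangle+o(\eps)|c|^2$. The terms of $Q_\mu(f)$ that contain both $b$ and $f_j$ are absorbed by means of \eqref{eq:fj}. This leaves
\[
Q_\mu(f)\geqslant\frac14\int|d\psi|^2+8\pi\eps|c_1'-c_2'|^2-o(\eps)|c|^2\geqslant-o(\eps)\int|df|^2.
\]
Hence $\lambda_k(\mu)\geqslant2-o(\eps)$, while $\mu(\Sp)=4\pi k-16\pi\eps$.
\end{proof}

Our last example oscillates on each bubble. Let $Y$ be a spherical harmonic of degree $\ell\geqslant4$ with $\int Y^2dv_0=1$, invariant under the rotation group of a cube. Such harmonics exist for arbitrarily large $\ell$. Put $\nu=(1+tY)dv_0$, where $t\to0^+$.

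Let $f=e+\psi$, where $e=\langle c,y\rangle$ and $\psi$ involves only degrees at least two. Then $\int Ye^2dv_0=0$, and $\int Y^2e^2dv_0=|c|^2/3$ by symmetry. The function $Ye$ involves only the degrees $\ell\pm1$. Completing the square, we obtain
\begin{align*}
Q_\nu(f)&=\int|d\psi|^2-\int\big(2\psi^2+4tYe\psi+2tY\psi^2\big)dv_0\\
&\geqslant-\frac{(4+o(1))t^2}{\ell^2-\ell-2}\cdot\frac{|c|^2}3\geqslant-\frac{(1+o(1))t^2}{2\pi(\ell^2-\ell-2)}\int|df|^2.
\end{align*}
Now take an axial configuration with $L\geqslant1/t$ so large that the error in \eqref{eq:AO} for $K=K_\nu$ is $o(t^2)$. By \eqref{eq:sum}, the measure $\mu=\sum_j(\Phi_j^{-1})_*\nu$, of mass $4\pi k$, satisfies
\begin{equation}\label{eq:osc}
8\pi k-\bar\lambda_k(\mu)\leqslant\frac{(4+o(1))k\,t^2}{\ell^2-\ell-2}.
\end{equation}

We rescale all these examples so that $\lambda_k(\mu)=2$. The scaling factor is $1+O(\eps)$ in Proposition \ref{prop:examples}, and $1+O(t^2)$ in \eqref{eq:osc}.

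\subsection{Optimality of the constants}
We prove Theorem \ref{thm:sharp}(i). Let $\mu$ be one of the above examples. Let $g_1',\dots,g_k'$ be the round metrics given by the assumed inequality, and let $G'$ be their sum. Then $S=\|\mu-dv_{G'}\|_{W^{-1,2}(G')}\to0$.

For smooth $f$, the functions $f\circ\Phi_j$ are bounded in $W^{1,2}(G')$. So $(\Phi_j)_*\mu$ and $(\Phi_j)_*dv_{G'}$ have the same weak limit, and its nonatomic part is $dv_0$. It follows that, after relabelling,
\[
r_j=d(g_j,g_j')\to0.
\]
In particular, $\max_{i\ne j} e^{-d(g_i',g_j')}=(1+o(1))\eps$. Proposition \ref{prop:examples}(ii) now gives $B\leqslant32\pi$.

For the example in \eqref{eq:osc}, the assumed inequality gives $S=O(t^{2/p})=O(t)$. We have
\[
(\Phi_j)_*dv_{g_j'}=(1+2r_j\langle\xi_j,y\rangle+O(r_j^2))\,dv_0
\]
for some $\xi_j\in\Sp$. Let $\chi_j$ be the cut-offs of $(g_j)$, with $\chi_1=1$ if $k=1$. For fixed smooth $f_j$, put $\varphi=\sum\chi_j\cdot f_j\circ\Phi_j$. By Lemma \ref{lem:cut}, $\|\varphi\|^2_{W^{1,2}(G')}\to\sum\|f_j\|^2_{W^{1,2}(g_0)}$, and
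\begin{equation}\label{eq:test}
\int\varphi\,d(\mu-v_{G'})=\sum_j\int f_j\,(tY-2r_j\langle\xi_j,y\rangle)\,dv_0+O\Big(t^2+\sum_jr_j^2\Big).
\end{equation}
Taking linear functions $f_j$, we get $r_j=O(t)$. Taking $f_j=Y$ for all $j$, we then get
\[
S^2\geqslant\frac{(1-o(1))k\,t^2}{\ell^2+\ell+1}.
\]
Comparison with \eqref{eq:osc} shows that $p=2$ and $A\leqslant4(\ell^2+\ell+1)/(\ell^2-\ell-2)$. It remains to let $\ell\to\infty$. \qed

\subsection{Optimality of the exponent}
We prove Theorem \ref{thm:sharp}(ii). Suppose that \eqref{eq:dirac} holds with some exponent $\gamma'>0$, and denote by $D$ the norm on its right-hand side. For our examples $D\to0$. Comparing the nonatomic parts of weak limits as above, we see that $\Phi^*g_0$ lies at a distance $r\to0$ from one of the metrics $g_j$.

Consider first the example in \eqref{eq:osc}. The atoms of the limit of $(\Phi_j)_*\mu$ lie at $\pm x$, so the points $\Phi_j\Phi^{-1}(p_i)$ converge to $\pm x$. Test with $f\circ\Phi_j\circ\Phi^{-1}$, where $f$ is smooth and supported in a fixed disk away from $\pm x$. As in \eqref{eq:test}, for some $\xi\in\Sp$,
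\[
\Big|\int f\,(tY-2r\langle\xi,y\rangle)\,dv_0\Big|\leqslant C_f\,(D+t^2+r^2).
\]
The functions $Y,y_1,y_2,y_3$ are linearly independent on the disk. Hence $t+r\leqslant C(D+t^2+r^2)$, and so $D\geqslant ct$. Together with \eqref{eq:osc}, this gives $\gamma'\geqslant2$.

Next, take the example of Proposition \ref{prop:examples}(i), for the axial configuration $(t_j)=(0,L,2L,\dots)$. One of the metrics lies at a distance $L+o(1)$ from $\Phi^*g_0$. So $\Phi_*\mu$ has density at least $c\eps^{-2}$ on some disk of radius $\eps$. This disk contains $k$ disjoint open disks of radius $\eps/k$, and one of them misses all the points $p_1,\dots,p_{k-1}$. A bump function of height $\eps^\alpha$ supported there has bounded norm in $X_\alpha$. Testing with it gives $D\geqslant c\eps^\alpha$. Since the deficit is at most $C\eps$, we conclude that $\gamma'\geqslant1/\alpha$. \qed

\end{document}
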